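\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bH}{\mathbb H}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\hU}{\mathsf U}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{proposition*}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
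\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[Base point freeness on irreducible symplectic varieties]{Base point freeness of ample line bundles on irreducible symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be an ample line bundle on a $2n$-dimensional irreducible symplectic variety of any of the known deformation types. We show that $mH$ is base point free for $m\geq n+1$ and defines an injective morphism for $m\geq n+2$. These are the bounds in Fujita's conjecture for a variety of half the dimension. For $n=1$ they are the bounds of Mayer and Saint-Donat for K3 surfaces. For an arbitrary deformation type, the same bounds hold as soon as the square of $H$ exceeds an explicit linear function of $n$.
\end{abstract}

\maketitle

\section*{Introduction}

Irreducible symplectic varieties are one of the three kinds of building blocks for projective manifolds with trivial first Chern class (\cite{Beauville}). In dimension two they are the K3 surfaces, and much of their theory has grown out of the attempt to carry theorems on K3 surfaces over to dimension $2n$. This article does so for base point freeness.

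The model is the following classical result.

\begin{proposition*}[\cite{Mayer}, \cite{SaintDonat}]
If $H$ is an ample line bundle on a K3 surface, then $mH$ is base point free for $m\geq 2$ and very ample for $m\geq 3$.
\end{proposition*}

For an ample line bundle $L$ on a smooth projective variety $Y$ of dimension $N$, Fujita's conjecture asserts that $K_Y+mL$ is base point free for $m\geq N+1$ and very ample for $m\geq N+2$. K3 surfaces do better than this. That observation led Rie\ss\ \cite{Riess1} to study base loci on irreducible symplectic varieties. She classified the base divisors of big and nef line bundles $H$, under assumptions which hold for K3$^{[n]}$-type and Kum$^n$-type, and deduced that $2H$ has no base divisor. Agostini and H\"oring \cite{AH} proved the last statement without assumptions.

Base loci of higher codimension do occur (\cite{Riess2}). The results on them in \cite{Debarre,Riess2,Varesco,Pilastro} concern particular varieties, or the general members of certain moduli spaces. To our knowledge, the best bound valid for all polarized varieties of a given deformation type is $m\geq 2n+1$. It comes from the recent proof of Fujita's freeness conjecture in \cite{OpenAI}, which was preceded by a linear bound of Han \cite{Han}, and it makes no use of the symplectic form.

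We show that the dimension $2n$ can be replaced by $n$.

\begin{theorem*}[see Theorem \ref{thm:main}]
Let $X$ be a $2n$-dimensional irreducible symplectic variety of K3$^{[n]}$-type, Kum$^n$-type, OG6-type or OG10-type, and let $H$ be an ample line bundle on $X$. Then $mH$ is base point free for all $m\geq n+1$, and the associated morphism is injective for all $m\geq n+2$.
\end{theorem*}

There is no genericity assumption on $X$, and no condition on the square or the divisibility of $H$. To state the result for other deformation types, let $Q$ be the positive multiple of the Beauville--Bogomolov--Fujiki form which is a primitive integral polynomial on $H^2(X,\bZ)$.

\begin{theorem*}[see Theorem \ref{thm:main}]
Let $H$ be an ample line bundle on an arbitrary irreducible symplectic variety of dimension $2n$. Then $mH$ is base point free for all $m>n+n/Q(H)$. In particular, $(n+1)H$ is base point free if $Q(H)>n$.
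\end{theorem*}

The reason for the number $n$ is that subvarieties of more than half the dimension cannot have small degree.

\begin{theorem*}[see Theorem \ref{thm:degree}]
If $X$ is of one of the four known types, then $H^d\cdot W\geq d!/n!$ for every subvariety $W\subseteq X$ of dimension $d\geq n$.
\end{theorem*}

To exploit this we need a numerical criterion which loses almost nothing. We prove in Theorem \ref{thm:criterion} that $K_Y+mL$ is base point free if, for some positive numbers $a_j$,
\[
L^d\cdot W\geq a_1\cdots a_d\quad\text{for all $W$ of dimension $d\geq1$},\qquad m>\frac1{a_1}+\dots+\frac1{a_N}.
\]
In our situation the sum is $n+\frac1{n+1}+\dots+\frac1{2n}<n+\log 2$. On surfaces, conditions of this shape go back to Reider \cite{Reider} and Langer \cite{Langer}. In higher dimension one should compare Koll\'ar's condition $L^d\cdot W>c_d^d$, $m\geq\sum d/c_d$ (\cite[Section 5]{KollarPairs}).

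The proof of the criterion cuts down log canonical centers as in \cite{AS,Kawamata,Helmke}. The cutting is done with basis type divisors, which come from K-stability (\cite{FO,BJ,AZ}). The idea of attacking Fujita's conjecture by testing all bases of a space of sections at once, and the use of the flag variety for semicontinuity, are present in \cite{OpenAI}. That paper minimizes an exponential average of vanishing orders. We instead attach one space of functions to each center in a chain, and compare all of them at a general point by means of local retractions (Proposition \ref{prop:key}). No result of \cite{OpenAI} is used.

We do not prove that $(n+2)H$ separates tangent vectors, and we do not treat line bundles which are only big and nef. We also do not know whether $n+1$ is optimal for $n\geq2$.

\bigskip

Sections \ref{sec:basic} to \ref{sec:systems} contain the preparations. The main theorem is stated in Section \ref{sec:main} and reduced there to the numerical criterion and the degree bound. The criterion is proved in Section \ref{sec:proof}. The degree bound is proved for K3$^{[n]}$-type, Kum$^n$-type and O'Grady's examples in Sections \ref{sec:K3n}, \ref{sec:Kum} and \ref{sec:OG}.

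\section{Basic facts on irreducible symplectic varieties}\label{sec:basic}

We work over $\bC$. Varieties are irreducible and reduced, and subvarieties are closed. A rational cohomology class is called \emph{integral} if it is the image of a class with integer coefficients.

\begin{definition}
A smooth projective variety $X$ is \emph{irreducible symplectic} if $\pi_1(X)$ is trivial and $H^0(X,\Omega_X^2)$ is spanned by a symplectic form.
\end{definition}

We write $\dim X=2n$. Let $q(\alpha)=(\alpha,\alpha)$ be the Beauville--Bogomolov--Fujiki form, so that $\int_X\alpha^{2n}=C_X\,q(\alpha)^n$. Let $Q$ be the positive multiple of $q$ whose coefficients in a basis of $H^2(X,\bZ)$ are coprime integers. If $H$ is ample, then $Q(H)$ is a positive integer.

We say that $X$ is \emph{of known type} if it is deformation equivalent to one of the following (see \cite{Beauville,Rapagnetta}). Here $\hU$ denotes the hyperbolic plane.
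\begin{itemize}
\item[--] The Hilbert scheme $S^{[n]}$ of a projective K3 surface $S$. For $n\geq2$ its lattice is $H^2(S,\bZ)\oplus\bZ\delta$.
\item[--] The generalized Kummer variety $K\subset S^{[n+1]}$ of an abelian surface $S$, with $n\geq2$. Its lattice is the orthogonal sum $H^2(S,\bZ)\oplus\bZ\delta$, where $q(\delta)=-2(n+1)$.
\item[--] OG6, with lattice $\hU^3\oplus\langle-2\rangle^2$ and $C_X=60$.
\item[--] OG10, with lattice $\hU^3\oplus E_8(-1)^2\oplus A_2(-1)$ and $C_X=945$.
\end{itemize}
In all these cases $q$ is even and $Q=q/2$.

\begin{proposition}[{Bogomolov, Verbitsky; see \cite[Proposition 24.1]{GHJ}}]\label{prop:BV}
If $\alpha\in H^2(X,\bC)$ satisfies $q(\alpha)=0$, then $\alpha^{n+1}=0$.
\end{proposition}

This already gives a degree bound for every deformation type.

\begin{lemma}\label{lem:gauss}
Let $W\subseteq X$ be a subvariety of dimension $d=n+k$ with $k\geq1$. The polynomial $F_W(\alpha)=\int_W\alpha^d$ is divisible by $Q^k$ in the ring of integral polynomials on $H^2(X,\bZ)$. In particular, $H^d\cdot W\geq Q(H)^k$ for every ample $H$.
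\end{lemma}

\begin{proof}
By Proposition \ref{prop:BV}, all derivatives of $F_W$ of order less than $k$ vanish on the quadric $Q=0$. Since $Q$ has rank at least three, it is irreducible over $\bC$. Thus $Q^k$ divides $F_W$, and the quotient has integral coefficients by Gauss's lemma.
\end{proof}

\section{Log canonical centers}\label{sec:lc}

Let $Y$ be a smooth variety. By a \emph{divisor over $Y$} we mean a prime divisor $E$ on a smooth variety which is proper and birational over $Y$. Its \emph{center} is its image in $Y$, and $A(E)\geq1$ is its log discrepancy. An effective $\bQ$-divisor $\Delta$ is \emph{lc at a point $p$} if $\ord_E\Delta\leq A(E)$ for every $E$ whose center contains $p$. In this case, those $E$ for which equality holds are the \emph{lc places}, and their centers are the \emph{lc centers} through $p$.

We need three known results.

\begin{proposition}[{\cite[Proposition 1.5 and Theorem 1.6]{Kawamata}}]\label{prop:kaw}
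Let $\Delta$ be lc at $p$. Every irreducible component through $p$ of the intersection of two lc centers is an lc center. The minimal lc center through $p$ is normal at $p$.
\end{proposition}

\begin{proposition}[{\cite[Proposition 5 and Theorem 10]{KollarSources}}]\label{prop:link}
Let $\Delta$ be lc at $p$, and suppose that $\{p\}$ is an lc center. Then there is a crepant dlt model over a neighbourhood of $p$, and every lc center of this model whose image contains $p$ contains an lc center with image $\{p\}$.
\end{proposition}

\begin{theorem}[{Connectedness theorem, \cite[Theorem 5.48]{KM}}]\label{thm:conn}
Let $\pi\colon Y'\to Y$ be proper and birational, with $Y'$ smooth. Let $\Theta$ be a $\bQ$-divisor on $Y'$ with simple normal crossing support, such that $\pi_*\Theta$ is effective and $-(K_{Y'}+\Theta)$ is $\pi$-nef. Then the union of the components of $\Theta$ with coefficient at least one is connected near every fibre of $\pi$.
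\end{theorem}

The next lemma is a form of inversion of adjunction (compare \cite{Hacon}). It will allow us to modify functions away from an lc center.

\begin{lemma}\label{lem:adj}
Let $B$ be lc at $p$, and let $W$ be an lc center of $B$ through $p$. Consider finitely many non-zero regular functions $f_k,f_k'$ with $f_k|_W=f_k'|_W$, and rational numbers $\gamma_k\geq0$. Put $D=\sum\gamma_k\dv f_k$ and $D'=\sum\gamma_k\dv f_k'$. If $B+D$ is lc at $p$, then so is $B+D'$.
\end{lemma}

\begin{proof}
We may assume that all $\gamma_k$ are positive. Let $\pi\colon Y'\to Y$ be a log resolution of $B+D+D'$ and of the ideal $I_W$, on which an lc place of $B$ with center $W$ appears. Let $F$ run through the components of the resulting simple normal crossing divisor. After shrinking $Y$, each $F$ meets $\pi^{-1}(p)$. By assumption
\[
b_F:=A(F)-\ord_FB\geq\ord_FD.
\]
Fix a rational number $0<\theta<1$. For small rational $\varepsilon>0$, let $\eta$ be maximal such that
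\[
b_F':=b_F+\varepsilon\ord_FB-\eta\ord_FI_W\geq0\quad\text{for all }F.
\]
The chosen lc place shows that $\eta=O(\varepsilon)$. Let $\mathcal E$ be the non-empty set of those $F$ with $b_F'=0$. If $\varepsilon$ is small enough, the following holds.
\begin{itemize}
\item[--] If $F\in\mathcal E$, then $b_F=0$. Hence $\ord_FD=0$ and $\ord_FB>0$. The latter forces $\ord_FI_W>0$.
\item[--] If $F\notin\mathcal E$, then $b_F'>\theta\ord_FD$. For $b_F>0$ this follows from $b_F>\theta\ord_FD$, and for $b_F=0$ it follows from $\ord_FD=0$.
\end{itemize}
So for $F\in\mathcal E$, the functions $\pi^*f_k$ and $\pi^*f_k'$ have the same non-zero restriction to $F$. In particular $\ord_FD'=0$. If another component $F'$ meets $F$, then $\ord_{F'}f_k=\ord_{F'}f_k'$, since both numbers equal the order of this restriction along a component of $F\cap F'$.

Write $I_W\cO_{Y'}=\cO_{Y'}(-G)$ and $\Theta=\sum_F(1-b_F'+\theta\ord_FD')F$. Then
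\[
K_{Y'}+\Theta=\pi^*\big(K_Y+(1-\varepsilon)B+\theta D'\big)+\eta G,
\]
so Theorem \ref{thm:conn} applies. The members of $\mathcal E$ have coefficient one in $\Theta$, and any other component meeting one of them has coefficient less than one. By connectedness, no coefficient exceeds one. Thus $b_F'\geq\theta\ord_FD'$ for all $F$. Now let $\varepsilon\to0$ and then $\theta\to1$.
\end{proof}

Sections are produced in the usual way.

\begin{lemma}\label{lem:nadel}
Let $Y$ be projective and $L$ ample. Suppose that $\Delta\sim_\bQ tL$ is lc at $x$ and has $\{x\}$ as an lc center. Then for every integer $m>t$, some section of $K_Y+mL$ does not vanish at $x$. Suppose in addition that $\ord_{E'}\Delta\geq A(E')$ for a divisor $E'$ whose center contains a point $y$ but not $x$. Then the section can be chosen to vanish at $y$.
\end{lemma}

\begin{proof}
If $E'$ is given, add to $\Delta$ a small multiple of a member of some $|kL|$ which contains the center of $E'$ but not $x$. We may thus assume that $\ord_{E'}\Delta>A(E')$. Let $E$ be an lc place with center $\{x\}$, and consider the multiplier ideal
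\[
J=\mathcal J\big((1-\varepsilon)\Delta\cdot\mathfrak m_x^{\varepsilon A(E)}\big),\qquad 0<\varepsilon\ll1.
\]
Its zero scheme has $x$ as an isolated point, and it contains $y$ if $E'$ is given. By Nadel vanishing (\cite[Section 9.4]{Lazarsfeld}), every section of $K_Y+mL$ on this scheme extends to $Y$.
\end{proof}

\section{Semistable systems of functions}\label{sec:systems}

In this section $U$ is a smooth affine variety of dimension $N$.

A basis of a finite-dimensional vector space is \emph{adapted} to a filtration if each step of the filtration is spanned by part of the basis. Any two filtrations have a common adapted basis. For a finite-dimensional subspace $V\subseteq\cO(U)$ and a divisor $E$ over $U$, put
\[
S_E(V)=\max\Big\{\sum_{f\in\mathcal B}\ord_Ef\ \Big|\ \mathcal B\text{ is a basis of }V\Big\}.
\]
The maximum is attained by the bases adapted to the filtration by $\ord_E$. We call them \emph{adapted to $E$}.

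\begin{definition}
A \emph{system} $\Sigma=(V_i,\gamma_i)_{0\leq i<l}$ consists of finite-dimensional subspaces $V_i\subseteq\cO(U)$ and rational numbers $\gamma_i\geq0$. A \emph{basis divisor} of $\Sigma$ is a divisor
\[
\sum_i\gamma_i\sum_{f\in\mathcal B_i}\dv f,
\]
where $\mathcal B_i$ is a basis of $V_i$. Put $S_E(\Sigma)=\sum\gamma_iS_E(V_i)$. The system is \emph{semistable at $p$} if all its basis divisors are lc at $p$. Equivalently, $S_E(\Sigma)\leq A(E)$ for every $E$ whose center contains $p$. A divisor $E$ is \emph{critical} if $S_E(\Sigma)=A(E)$.
\end{definition}

If $\Sigma$ is semistable at $p$, then a divisor whose center contains $p$ is critical if and only if it is an lc place of some basis divisor. Any two such divisors are lc places of one and the same basis divisor.

\begin{lemma}\label{lem:open}
\begin{enumerate}
\item The set of points at which $\Sigma$ is semistable is open.
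\item Fix $p$ and the spaces $V_i$. There is a finite set of divisors $E$ with centers containing $p$, such that for every choice of the $\gamma_i$, semistability at $p$ is equivalent to the inequalities $S_E(\Sigma)\leq A(E)$ for $E$ in this set.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be the product of the varieties of complete flags in the $V_i$. For $\phi\in P$, let $\mathfrak a_{i,\phi}$ be the product of the ideals generated by the non-zero members of the $i$-th flag. Then $\ord_E\mathfrak a_{i,\phi}\leq S_E(V_i)$, with equality if the flag refines the filtration by $\ord_E$. So $\Sigma$ is semistable at $p$ if and only if $\prod_i\mathfrak a_{i,\phi}^{\gamma_i}$ is lc at $p$ for all $\phi$.

These ideals form algebraic families. By semicontinuity of log canonical thresholds (\cite{DK}, \cite[Section 9.5.D]{Lazarsfeld}), the pairs $(p,\phi)$ for which the product is not lc at $p$ form a closed subset of $U\times P$. As $P$ is projective, (i) follows.

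By generic smoothness and Noetherian induction, $P$ has a finite stratification such that the ideals have a simultaneous log resolution over each stratum. So only finitely many vectors $\big(A(E),(\ord_E\mathfrak a_{i,\phi})_i\big)$ arise from the components $E$ of the normal crossing divisors on these resolutions. For each vector arising from a component whose center contains $p$, choose one such component. These divisors satisfy (ii).
\end{proof}

We write $\Sigma_i$ for the subsystem $(V_h,\gamma_h)_{h<i}$.

\begin{definition}
A \emph{chain at $p$} consists of a system $\Sigma=(V_i,\gamma_i)_{0\leq i<l}$ which is semistable at $p$, and of subvarieties $U=W_0\supsetneq W_1\supsetneq\dots\supsetneq W_l\ni p$, such that
\begin{itemize}
\item[--] the restriction $V_i\to\cO(W_i)$ is injective for $0\leq i<l$, and
\item[--] $W_i$ is the center of a divisor which is critical for $\Sigma_i$, for $1\leq i\leq l$.
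\end{itemize}
The chain is \emph{complete} if $W_l=\{p\}$.
\end{definition}

By semistability, the divisors in the second condition are also critical for $\Sigma$. The empty system gives a chain with $l=0$ at every point.

\begin{lemma}\label{lem:extend}
Consider a chain at $p$ and a subspace $V_l\subseteq\cO(U)$ with $2\leq\dim V_l<\infty$ which restricts injectively to $W_l$. There is a largest rational number $\gamma(p)\geq0$ such that the system obtained by adding $(V_l,\gamma(p))$ is semistable at $p$. Together with a suitable subvariety $W_{l+1}\subsetneq W_l$, this system extends the chain.
\end{lemma}

\begin{proof}
Some non-zero element of $V_l$ vanishes at $p$, so the possible coefficients of $V_l$ are bounded. By Lemma \ref{lem:open}(ii) there is a largest one, and for this value there is a critical divisor $E$ with $S_E(V_l)>0$ whose center $Z$ contains $p$. Some non-zero element of $V_l$ vanishes on $Z$, so $W_l\not\subseteq Z$.

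Let $W_{l+1}$ be a component of $W_l\cap Z$ through $p$. For $l=0$ this is $Z$. For $l>0$, both $W_l$ and $Z$ are lc centers of one basis divisor of the new system, and by Proposition \ref{prop:kaw} so is $W_{l+1}$.
\end{proof}

For positive real numbers $u_1,\dots,u_d$, list the values $\sum_{j=1}^dk_ju_j$ for $k\in\bZ_{\geq0}^d$ in increasing order, with multiplicities. Let $s(h;u_1,\dots,u_d)$ be the sum of the first $h$ of them. The following estimate is the central step. The singularities of the $W_i$ do not enter it.

\begin{proposition}\label{prop:key}
Consider a chain, and put $d_i=\dim W_i$. For all positive real numbers $u_1,\dots,u_N$,
\[
\sum_{i<l}\gamma_i\,s(\dim V_i;u_1,\dots,u_{d_i})\leq u_1+\dots+u_N.
\]
\end{proposition}

\begin{proof}
The assertion only involves the numbers $\gamma_h$, $\dim V_h$ and $d_h$. Keeping these fixed, we will modify the data until each $V_h$ consists of functions of $d_h$ variables. We show by descending induction on $i$ that the following can be arranged.
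\begin{itemize}
\item[(a$_i$)] The system $\Sigma$ is semistable at $p$, and $\Sigma_i$ with $W_0,\dots,W_i$ is a chain at $p$.
\item[(b$_i$)] There are morphisms of varieties $U\to T_i\to T_{i+1}\to\dots\to T_l=\{\text{point}\}$ such that $W_i$ dominates each $T_h$. For $i\leq h<l$, we have $\dim T_h=d_h$ and the space $V_h$ is pulled back from $T_h$.
\end{itemize}
For $i=l$ this is the hypothesis. Assume that it holds for some $i\geq1$, and put $W=W_{i-1}$. If $i=1$, it suffices to take $T_0=U$. So let $i\geq2$.

Since $W$ contains $W_i$, it dominates each $T_h$. Hence all $V_h$ with $h\geq i-1$ restrict injectively to $W$. By Lemma \ref{lem:open}(i) we can move $p$ to a smooth point of $W$ at which $\Sigma$ is still semistable. Then (a$_{i-1}$) holds.

Choose a morphism $U\to\bA^{\dim W}$ whose restriction to $W$ is \'etale at $p$. A sufficiently small affine neighbourhood $U'$ of $(p,p)$ in $U\times_{\bA^{\dim W}}W$ is irreducible and \'etale over $U$, and the preimage $W'\subseteq U'$ of $W$ is an open subset of the diagonal. The second projection $\rho\colon U'\to W$ restricts to an open immersion on $W'$.

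Pull $\Sigma$ back to $U'$ along the first projection. Replace $W_{i-1}$ by $W'$, and replace $W_{i-2},\dots,W_0$ successively by components of their preimages, each containing the previous one. Log discrepancies, orders of vanishing and log canonicity are preserved by \'etale pullback, so (a$_{i-1}$) still holds.

For $h\geq i-1$ we now replace $V_h$ by $V_h'=\rho^*(V_h|_W)$. This gives (b$_{i-1}$) for the morphisms $U'\xrightarrow{\rho}T_{i-1}:=W\to T_i$, and it does not change $\Sigma_{i-1}$. We must check that the new system $\Sigma'$ is semistable at $p$.

Let $G$ be a divisor over $U'$ whose center contains $p$. Let $E$ be a critical divisor for $\Sigma_{i-1}$ with center $W'$. Take a basis divisor $B$ of $\Sigma_{i-1}$ from bases adapted to both $E$ and $G$. Then $W'$ is an lc center of $B$. For $h\geq i-1$ choose bases of the $V_h'$ adapted to $G$. They complete $B$ to a basis divisor $B+D'$ of $\Sigma'$. The corresponding bases of the $V_h$ have the same restrictions to $W'$, and they complete $B$ to a basis divisor $B+D$ of $\Sigma$. This divisor is lc at $p$, so Lemma \ref{lem:adj} gives
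\[
S_G(\Sigma')=\ord_G(B+D')\leq A(G).
\]
The induction is complete.

We may therefore assume (a$_0$) and (b$_0$). By Lemma \ref{lem:open}(i) we may also assume that $p$ is a general point of $U$. By generic smoothness there are local coordinates $z_1,\dots,z_N$ at $p$ such that $V_h\subseteq\bC[[z_1,\dots,z_{d_h}]]$ for all $h$.

By continuity and homogeneity it suffices to treat coprime integers $u_j$. Let $E$ be the exceptional divisor of the weighted blow-up of $p$ with these weights. Then $A(E)=\sum u_j$. Order the monomials first by weight and then lexicographically. The space $V_h$ has a basis with pairwise distinct lowest monomials, and so $S_E(V_h)\geq s(\dim V_h;u_1,\dots,u_{d_h})$. The assertion follows from $S_E(\Sigma)\leq A(E)$.
\end{proof}

The last lemma of this section is only needed for the separation of points.

\begin{lemma}\label{lem:refine}
Let $\Sigma$ be semistable at $p$. Suppose that $\{p\}$ and $W\supsetneq\{p\}$ are centers of critical divisors. Then there are critical divisors $E_p$ and $E_W$ with these centers, such that every basis of any $V_i$ which is adapted to $E_p$ is also adapted to $E_W$.
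\end{lemma}

\begin{proof}
Take a basis divisor having $\{p\}$ and $W$ as lc centers. By Proposition \ref{prop:link}, a dlt model contains lc centers $Z_p\subsetneq Z_W$ with images $\{p\}$ and $W$. At the generic point of $Z_p$ the model is smooth and its boundary is $\{t_1\cdots t_b=0\}$ for local parameters $t_j$. We may assume that $Z_W=\{t_1=\dots=t_a=0\}$, where $a<b$.

Let $v$ and $v_\kappa$ be the monomial valuations with weights $(1,\dots,1,0,\dots,0)$ and $(\kappa,\dots,\kappa,1,\dots,1)$, where the first block has length $a$ and $\kappa$ is a positive integer. They are given by lc places with centers $W$ and $\{p\}$. Let $w(f)$ be the least degree in $t_{a+1},\dots,t_b$ of a monomial of $f$ with $v$-weight $v(f)$. Then
\[
\kappa v(f)\leq v_\kappa(f)\leq\kappa v(f)+w(f).
\]
The rank two valuation $(v,w)$ takes finitely many values on each $V_i\setminus\{0\}$. So for $\kappa\gg0$, the conditions $v(f)\geq k$ and $v_\kappa(f)\geq\kappa k$ are equivalent for all $f\in V_i$ and $k\in\bZ$. Thus the filtration by $v_\kappa$ refines the filtration by $v$.
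\end{proof}

\section{Main Theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $X$ be an irreducible symplectic variety of dimension $2n$, let $H$ be an ample line bundle on $X$, and let $m$ be an integer.
\begin{enumerate}
\item Suppose that $X$ is of known type. Then $mH$ is base point free if $m\geq n+1$, and it defines an injective morphism if $m\geq n+2$.
\item For arbitrary $X$, the line bundle $mH$ is base point free if $m>n+\frac n{Q(H)}$, and it defines an injective morphism if $m\geq n+\frac n{Q(H)}+\frac54$.
\end{enumerate}
\end{theorem}

In particular, both conclusions of (i) hold for every deformation type once $Q(H)\geq4n/3$. The theorem follows from the next two results, which are proved in the remaining sections.

\begin{theorem}\label{thm:criterion}
Let $L$ be an ample line bundle on a smooth projective variety $Y$ of dimension $N\geq1$. Let $a_1,\dots,a_N$ be positive real numbers, and put $\sigma=\sum_j1/a_j$. For subvarieties $W\subseteq Y$ of dimension $d\geq1$, consider the condition
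\begin{equation}\label{eq:degree}
L^d\cdot W\geq a_1\cdots a_d.
\end{equation}
\begin{enumerate}
\item If \eqref{eq:degree} holds for all $W$ through a point $x$, then $x$ is not a base point of $K_Y+mL$ for any integer $m>\sigma$.
\item If \eqref{eq:degree} holds for all $W$, and $a_j\geq1$ for all $j$, then $K_Y+mL$ defines an injective morphism for every integer $m\geq\sigma+\frac54$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:degree}
Let $X$ be an irreducible symplectic variety of known type and of dimension $2n$, and let $H$ be ample. Then $H^d\cdot W\geq d!/n!$ for every subvariety $W\subseteq X$ of dimension $d\geq n$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We apply Theorem \ref{thm:criterion} with $K_X=0$, and with $a_j=1$ for $j\leq n$. In case (i), Theorem \ref{thm:degree} allows us to take $a_j=j$ for $n<j\leq2n$. Then
\[
\sigma=n+\frac1{n+1}+\dots+\frac1{2n}<n+\log2<n+\frac34.
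\]
In case (ii), Lemma \ref{lem:gauss} allows us to take $a_j=Q(H)$ for $j>n$. Then $\sigma=n+n/Q(H)$.
\end{proof}

One also obtains information on the base points of $H$ itself. For $n=1$, the subvarieties in the following statement are the curves of degree one that appear in Mayer's description of the base locus.

\begin{corollary}
Let $H$ be an ample line bundle on an arbitrary irreducible symplectic variety of dimension $2n$, with $Q(H)\geq(n+1)^{n+2}$. Then every base point of $H$ lies on a subvariety $W$ of dimension $1\leq d\leq n$ with $H^d\cdot W<(n+1)^d$.
\end{corollary}

\begin{proof}
Take $a_j=n+1$ for $j\leq n$ and $a_j=(n+1)^2$ for $j>n$. Then $\sigma<1$, and \eqref{eq:degree} holds for $d>n$ by Lemma \ref{lem:gauss}. By Theorem \ref{thm:criterion}(i), it must fail for some subvariety through any given base point.
\end{proof}

\begin{remark}
The term $n$ in $\sigma$ cannot be lowered by better general degree bounds. Let $S\subset\bP^3$ be a smooth quartic containing a line $\ell$. The determinant $H$ of the tautological bundle $\cO_S(n)^{[n]}$ is very ample on $S^{[n]}$, and it restricts to $\cO(1)$ on $\ell^{[n]}\cong\bP^n$. So subvarieties of degree one occur in every dimension $d\leq n$. At the other end, Theorem \ref{thm:degree} is sharp for $d=2n$ when $X$ is of K3$^{[n]}$-type and $q(H)=2$.
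\end{remark}

\section{Proof of the numerical criterion (Theorem \ref{thm:criterion})}\label{sec:proof}

We construct a complete chain, and use Proposition \ref{prop:key} to bound the degree of a suitable basis divisor.

Fix $x\in Y$, and for part (ii) a second point $y\neq x$. Choose $r$ such that $rL$ is very ample, and a divisor $L_\infty\in|rL|$ avoiding these points. Put $U=Y\setminus L_\infty$. For $0\neq f\in\cO(U)$, let $\deg f$ be the least integer $k\geq0$ such that $\dv f+kL_\infty$ is effective on $Y$. A basis divisor on $U$ then extends to an effective divisor $\Delta\sim_\bQ tL$ on $Y$, where
\[
t=r\sum_i\gamma_i\sum_{f\in\mathcal B_i}\deg f.
\]
We call $t$ its \emph{cost}.

Fix a large integer $M$, and put $D_d=\lceil r^da_1\cdots a_d\rceil$. Let $W\subseteq U$ be a subvariety of dimension $d\geq1$ whose closure satisfies \eqref{eq:degree}. This closure has degree at least $D_d$ in the embedding by $|rL|$. A general linear projection gives functions $z_1,\dots,z_d,w$ of degree at most one, such that the $z_j$ are algebraically independent on $W$, and $w|_W$ has degree at least $D_d$ over $\bC(z_1,\dots,z_d)$. Let $V(W)$ be the span of the monomials
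\begin{equation}\label{eq:monomials}
z_1^{k_1}\cdots z_d^{k_d}w^b,\qquad k_1+\dots+k_d\leq M,\quad0\leq b<D_d.
\end{equation}
This space restricts injectively to $W$. Its dimension $h_d=D_d\binom{M+d}d$ does not depend on $W$.

We only use chains with $V_i=V(W_i)$. For such a chain put
\[
c_i=\frac{rM\gamma_ih_{d_i}}{d_i+1}.
\]
In what follows, $o(1)$ refers to $M\to\infty$. These terms depend only on $M$, $N$, $r$, the $a_j$ and the weights $u_j$ chosen below, and not on the chain.

All elements of $V_i$ have degree at most $M+D_{d_i}$. The average degree of the monomials \eqref{eq:monomials} is at most $\frac d{d+1}M+D_d$, and a basis adapted to the degree filtration minimizes the average degree. So the contribution of $\mathcal B_i$ to the cost is at most
\begin{equation}\label{eq:cost}
\begin{cases}
(1+o(1))(d_i+1)c_i&\text{for an arbitrary basis},\\
(1+o(1))\,d_ic_i&\text{for a basis adapted to the degree}.
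\end{cases}
\end{equation}

On the other hand, counting lattice points in a simplex shows that
\[
s(h;u_1,\dots,u_d)\sim\frac d{d+1}\,h\,(d!\,h\,u_1\cdots u_d)^{1/d}\qquad(h\to\infty).
\]
Since $d!\,h_d\geq(rM)^da_1\cdots a_d$, Proposition \ref{prop:key} gives, for fixed positive $u_1,\dots,u_N$,
\begin{equation}\label{eq:basic}
\sum_id_ic_i\Big(\prod_{j\leq d_i}a_ju_j\Big)^{1/d_i}\leq(1+o(1))\sum_{j=1}^Nu_j.
\end{equation}
The choice $u_j=1/a_j$ yields
\begin{equation}\label{eq:sigma}
\sum_id_ic_i\leq\sigma+o(1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:criterion}(i)]
By Lemma \ref{lem:extend} there is a complete chain at $x$. Let $E$ be a critical divisor with center $\{x\}$. Choose the bases of all $V_i$ adapted to both $E$ and the degree. The resulting divisor is lc at $x$ and has $\{x\}$ as an lc center. By \eqref{eq:cost} and \eqref{eq:sigma}, its cost is at most $\sigma+o(1)$. This is less than $m$ for large $M$, so Lemma \ref{lem:nadel} applies.
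\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}(ii)]
By (i), it suffices to find a section which vanishes at exactly one of the points $x$ and $y$.

Suppose that $\Sigma_k$ and $W_0,\dots,W_k$ form a chain at both $x$ and $y$. This holds for $k=0$. Put $V_k=V(W_k)$, and consider the numbers $\gamma(x)$ and $\gamma(y)$ from Lemma \ref{lem:extend}. After exchanging the points if necessary, we have $\gamma(x)\geq\gamma(y)$. Put $\gamma_k=\gamma(x)$.

If $\gamma(x)>\gamma(y)$, we stop. In this case $\Sigma_{k+1}$ is semistable at $x$ but not at $y$. If $\gamma(x)=\gamma(y)$, we extend the chain at $y$ by Lemma \ref{lem:extend}. If the new subvariety contains $x$, we have a longer chain at both points and repeat the step. Otherwise we stop.

The dimensions decrease, so the procedure ends. In both ways of stopping, there is a divisor $E'$ whose center contains $y$ but not $x$, such that
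\begin{equation}\label{eq:y}
S_{E'}(\Sigma_{k+1})\geq A(E').
\end{equation}
Now extend $W_0,\dots,W_k$ to a complete chain at $x$, beginning with the same pair $(V_k,\gamma_k)$. Let $E$ be a critical divisor with center $\{x\}$. We distinguish two cases.

\medskip
\emph{Case 1: $\dim W_k\geq2$.}
For $i\leq k$ choose bases adapted to $E$ and $E'$. For $i>k$ choose bases adapted to $E$ and the degree. By \eqref{eq:y}, Lemma \ref{lem:nadel} gives the desired section if the cost is less than $m$.

Put $e_j=(1+1/j)^j$, which is an increasing sequence with limit $e$. Put $w_1=w_2=\frac32$, and $w_j=e_j/e_{j-1}$ for $j\geq3$. Then $(w_1\cdots w_d)^{1/d}=(d+1)/d$ for $d\geq2$. So \eqref{eq:basic} with $u_j=w_j/a_j$ gives
\[
\sum_{d_i\geq2}(d_i+1)c_i+\sum_{d_i=1}c_i\leq\sum_j\frac{w_j}{a_j}+o(1).
\]
By \eqref{eq:cost}, the cost is therefore at most $\sum_jw_j/a_j+o(1)$. Since $a_j\geq1$,
\[
\sum_j\frac{w_j}{a_j}\leq\sigma+\sum_j(w_j-1)\leq\sigma+1+\frac{e-e_2}{e_2}<\sigma+\frac54.
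\]
Thus the cost is less than $m$ for large $M$.

\medskip
\emph{Case 2: $\dim W_k=1$.}
Let $C$ be the closure of $W_k$ in $Y$. If $C=Y$, the assertion follows from Riemann--Roch, since $m\geq2$ and $m\deg L>\sigma a_1+1=2$. So assume $k\geq1$.

By Lemma \ref{lem:refine} we may choose $E$ such that all bases adapted to $E$ are also adapted to a critical divisor with center $W_k$. Choose bases adapted to $E$ and the degree. The resulting divisor $\Delta$ has cost at most $\sigma+o(1)$. It is lc at $x$, and both $\{x\}$ and $C$ are lc centers. If $\Delta$ is not lc at $y$, or if $\{y\}$ is an lc center, then Lemma \ref{lem:nadel} applies directly.

Otherwise $C$ is the minimal lc center through $y$, and so it is smooth at $y$ by Proposition \ref{prop:kaw}. For $b\gg0$ put $\nu=b-2p_a(C)$. The line bundle $(bL|_C)(-\nu y)$ has degree at least $2p_a(C)$, and hence is globally generated. By Serre vanishing there is thus a section $\tau\in H^0(Y,bL)$ with $\tau(x)\neq0$ whose restriction to $C$ vanishes at $y$ to some order $\nu'\geq\nu$.

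Near $y$, the section $\tau$ has the same restriction to $C$ as a unit times $z^{\nu'}$, where $z$ defines a smooth divisor transversal to $C$. For a rational number $\theta>1/\nu$, the divisor $\Delta+\theta\nu'\dv z$ is not lc at $y$. By Lemma \ref{lem:adj}, neither is $\Delta+\theta\dv\tau$. The latter divisor agrees with $\Delta$ near $x$, and the additional cost $\theta b$ can be made arbitrarily close to one. Since $\sigma+1<m$, Lemma \ref{lem:nadel} concludes the proof.
\end{proof}

\section{Degrees of subvarieties for K3$^{[n]}$-type}\label{sec:K3n}

For the two infinite series, Theorem \ref{thm:degree} follows from a topological statement.

\begin{proposition}\label{prop:divided}
Let $X$ be of K3$^{[n]}$-type or of Kum$^n$-type. For every $\alpha\in H^2(X,\bZ)$, the class $n!\,e^\alpha=\sum_d\frac{n!}{d!}\alpha^d$ is integral.
\end{proposition}

Indeed, $H^d\cdot W$ is then a positive multiple of $d!/n!$ for $d\geq n$. The proposition is invariant under deformation, so it suffices to prove it for Hilbert schemes and for generalized Kummer varieties. We start with a formula which applies to both.

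Let $S$ be a projective K3 surface or an abelian surface. By \cite{Nakajima}, the space $\bH=\bigoplus_mH^*(S^{[m]},\bQ)$ is the free supercommutative algebra on generators $p_k(a)$ of weight $k\geq1$, which are linear in $a\in H^*(S,\bQ)$. Products and the symbol $\exp$ in $\bH$ refer to this algebra structure, while $e^\alpha$ refers to the cup product. Let $\bH_\bZ$ be the subring generated by the $p_k(a)$ with $a$ integral. It consists of integral classes, because Nakajima's operators are given by integral correspondences.

For $a\in H^*(S)$, let $a_m\in H^*(S^{[m]})$ be the class induced by $\sum_i\mathrm{pr}_i^*a$ on $S^m$. The classes in the lattices of Section \ref{sec:basic} are $\lambda_m+b\delta$ with $\lambda\in H^2(S,\bZ)$ and $b\in\bZ$, where $\delta=-c_1(\cO_S^{[m]})$.

We use the description of the cup product due to Lehn and Sorger (\cite[Theorem 3.2]{LS}). The ring $H^*(S^{[m]},\bQ)$ is the invariant part of an algebra
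\[
\bigoplus_{\pi\in\mathfrak S_m}H^*(S,\bQ)^{\otimes\{\text{cycles of }\pi\}}\cdot\pi.
\]
If $\pi$ has cycle lengths $\mu=(\mu_1,\dots,\mu_\ell)$, the identification sends $(a_1\otimes\dots\otimes a_\ell)\pi$ to $\frac1{m!}p_\mu(a_1\otimes\dots\otimes a_\ell)$, where $p_\mu(a_1\otimes\dots\otimes a_\ell)=\prod_ip_{\mu_i}(a_i)$. The class $\lambda_m$ corresponds to $\sum_i\mathrm{pr}_i^*\lambda\cdot\mathrm{id}$, and $\delta$ corresponds to the sum of all transpositions.

Consider a sequence of transpositions with product $\pi$, and let $B$ run through the orbits of the group they generate. Suppose that $B$ supports $r_B$ of the transpositions and $\ell_B$ cycles of $\pi$, and define the genus $g_B\geq0$ by $r_B=|B|+\ell_B-2+2g_B$. Iterating the multiplication rule of \cite[Section 2]{LS} shows that the product of the transpositions in the algebra is
\[
\Big(\bigotimes_B\Delta_*\big((-c_2(S))^{g_B}\big)\Big)\cdot\pi.
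\]
Here $\Delta_*\colon H^*(S)\to H^*(S)^{\otimes\ell_B}$ is the comultiplication of \cite{LS}, which is the push-forward along the diagonal up to sign. By the projection formula, multiplication by $e^{\lambda_m}$ inserts a factor $e^{|B|\lambda}$ in the argument of each $\Delta_*$. Only $g_B\leq1$ contributes.

Let $\mu$ be a partition of $j$ with $\ell$ parts, and put $r=j+\ell-2+2g$. Let $h_{g,\mu}$ be the number of sequences of $r$ transpositions which generate a transitive subgroup of $\mathfrak S_j$ and whose product has cycle type $\mu$. Fix $b\in\bZ$, and for $x\in H^*(S,\bQ)$ put
\[
C_j(x)=\sum_{\mu\vdash j}\ \sum_{g=0,1}b^r\,\frac{h_{g,\mu}}{r!}\;p_\mu\Big(\Delta_*\big((-c_2(S))^gx\big)\Big).
\]
Sorting the sequences of transpositions by their orbits, we see that $m!\,e^{\lambda_m+b\delta}$ is the sum of $\prod_BC_{|B|}(e^{|B|\lambda})$ over all set partitions of $\{1,\dots,m\}$. Equivalently,
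\begin{equation}\label{eq:exp}
G(\lambda):=\sum_{m\geq0}e^{\lambda_m+b\delta}=\exp\Big(\sum_{j\geq1}\frac{C_j(e^{j\lambda})}{j!}\Big).
\end{equation}

\begin{lemma}\label{lem:connected}
Let $\lambda\in H^2(S,\bZ)$, and let $a\in H^i(S,\bZ)$ with $i\leq2$. Then $C_j(ae^{j\lambda})\in\bH_\bZ$ for all $j$.
\end{lemma}

\begin{proof}
The class $x=ae^{j\lambda}$ is integral, since $H^2(S,\bZ)$ is even. The Hurwitz numbers of genus zero and one are known explicitly (see \cite{GJ} and \cite{Vakil}). Let $N_\mu=j!/(|\mathrm{Aut}\,\mu|\prod\mu_i!)$ be the number of set partitions of type $\mu$. Then
\[
\frac{h_{g,\mu}}{r!}=N_\mu\,P_g(\mu)\prod_i\mu_i^{\mu_i},
\]
where $P_0(\mu)=j^{\ell-3}$ and
\[
24P_1(\mu)=j^\ell-j^{\ell-1}-\sum_{k=2}^\ell(k-2)!\,e_k(\mu)\,j^{\ell-k}.
\]
Here $e_k$ is the $k$-th elementary symmetric polynomial. As $c_2(S)$ is divisible by $24$, the terms with $g=1$ lie in $\bH_\bZ$.

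Now let $g=0$. The coefficient $h_{0,\mu}/r!$ is an integer for $\ell\geq3$, and it equals $j^{j-2}$ for $\ell=1$. For $\mu=(s,t)$ with $s\neq t$ it equals $\binom{j-1}{s-1}s^{s-1}t^t$. For $\mu=(s,s)$ it equals $\frac14\binom{2s}ss^{2s-1}$. This is an integer for even $s$. It is also an integer for odd $s\geq3$, because the $2$-adic valuation of $\binom{2s}s$ is the sum of the binary digits of $s$.

It remains to show that $p_{(1,1)}(\Delta_*x)\in2\bH_\bZ$. Expand the supersymmetric tensor $\Delta_*x$ in a homogeneous basis of $H^*(S,\bZ)$. The off-diagonal terms contribute in equal pairs, and the diagonal terms of odd degree contribute zero. Each remaining coefficient has the form $\pm\int_Sxv^2$, where $v$ is an integral class of degree $0$, $2$ or $4$. This number is even, because $\int_Sae^{2\lambda}$ is even and $H^2(S,\bZ)$ is an even lattice.
\end{proof}

Call a series $\sum f_j$, with $f_j\in\bH$ of weight $j$, \emph{admissible} if $j!f_j\in\bH_\bZ$ for all $j$. Products of admissible series are admissible. So is the exponential of an even admissible series without constant term, by the expansion over set partitions.

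\begin{proof}[Proof of Proposition \ref{prop:divided} for K3$^{[n]}$-type]
By \eqref{eq:exp} and Lemma \ref{lem:connected}, the series $G(\lambda)$ is admissible. Its part of weight $n$ is $e^{\lambda_n+b\delta}$.
\end{proof}

\section{Degrees of subvarieties for Kum$^n$-type}\label{sec:Kum}

Let $S$ be an abelian surface, put $m=n+1$, and let $K\subset S^{[m]}$ be the generalized Kummer variety. Restricting $G(\lambda)$ to $K$ only shows that $(n+1)!\,e^\alpha$ is integral, which is not enough for the main theorem. We gain the missing factor from the vanishing of $H^1(K,\bQ)$.

\begin{lemma}\label{lem:kummer}
Fix $b\in\bZ$. Modulo integral classes, the restriction of $n!\,e^{\lambda_m+b\delta}$ to $K$ does not depend on $\lambda\in H^2(S,\bZ)$.
\end{lemma}

\begin{proof}
Since $H^2(S,\bZ)=\bigwedge^2H^1(S,\bZ)$, it suffices to compare $\lambda$ and $\lambda+\xi\eta$ for $\xi,\eta\in H^1(S,\bZ)$. Let $\partial$ be the operator on $\bH$ which acts in weight $k$ as the cup product with $\xi_k$. It is the odd derivation with $\partial p_k(a)=k\,p_k(\xi a)$. Thus $\partial^2=0$, and the projection formula gives
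\[
\partial C_j(x)=j\,C_j(\xi x).
\]
Classes of weight $m$ in the image of $\partial$ restrict to zero on $K$, because $\xi_m$ does.

Put
\[
\zeta_j=\frac{C_j(\eta e^{j\lambda})}{j!},\qquad z_j=\partial\zeta_j=\frac{C_j(j\xi\eta\,e^{j\lambda})}{j!},\qquad\vartheta=\sum_{i\geq1}\frac{C_i(\xi e^{i\lambda})}{(i-1)!}.
\]
All three numerators lie in $\bH_\bZ$ by Lemma \ref{lem:connected}. So the series $G_j=G(\lambda)\exp(z_1+\dots+z_j)$ are admissible. They satisfy $\partial G_j=\vartheta G_j$. We have $G_0=G(\lambda)$, and by \eqref{eq:exp} the series $G_m$ agrees with $G(\lambda+\xi\eta)$ in weight $m$.

Now consider the odd series
\[
y_j=\sum_{k\geq1}\frac{\zeta_j\,z_j^{k-1}}{k!}.
\]
It is admissible, because $k!\,(j!)^k$ divides $(kj)!$. Moreover $\partial y_j=\exp(z_j)-1$. Hence
\[
G_j-G_{j-1}=(\partial y_j)\,G_{j-1}=\partial(y_jG_{j-1})+y_j\,\vartheta\,G_{j-1}.
\]
Take the parts of weight $m$. The first term on the right restricts to zero on $K$. The second lies in
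\[
\sum_{i=1}^m\frac1{(i-1)!\,(m-i)!}\,\bH_\bZ\ \subseteq\ \frac1{n!}\,\bH_\bZ.
\]
Summing over $1\leq j\leq m$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:divided} for Kum$^n$-type]
Write $\alpha=(\lambda_m+b\delta)|_K$. The lattice $H^2(S,\bZ)\cong\hU^3$ represents every even integer. By Lemma \ref{lem:kummer} we may therefore assume that $\lambda^2=2(n+1)b^2$, that is, $q(\alpha)=0$. Then $\alpha^{n+1}=0$ by Proposition \ref{prop:BV}, and $n!\,e^\alpha=\sum_{d\leq n}\frac{n!}{d!}\alpha^d$ is integral.
\end{proof}

\section{Degrees of subvarieties for O'Grady's examples}\label{sec:OG}

In the two remaining cases the dimension is small enough for an argument which uses only the lattice and the Fujiki constant. A \emph{hyperbolic pair} is a pair of vectors $e,f$ with $Q(e)=Q(f)=0$ and $(e,f)=1$.

\begin{lemma}\label{lem:gcd}
Suppose that $q$ is even and that $H^2(X,\bZ)$ contains $\hU^3$. Let $W\subseteq X$ be a subvariety of dimension $d>n$. Then $H^d\cdot W$ is divisible by
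\[
\gcd\Big\{\frac{d!}{s!\,s!\,(d-2s)!}\ \Big|\ d-n\leq s\leq\frac d2\Big\}.
\]
\end{lemma}

\begin{proof}
Write $F_W=cF_0$ with $c\in\bZ$ and $F_0$ primitive, and fix a prime $p$. The polynomial $Q$ is irreducible over $\overline\bF_p$. By Lemma \ref{lem:gauss}, the reduction of $F_0$ has the form $Q^sg$, where $s\geq d-n$ and $Q$ does not divide $g$. Choose $0\neq v\in H^2(X,\bZ)\otimes\overline\bF_p$ with $Q(v)=0$ and $g(v)\neq0$. Every hyperplane in $\hU^3\otimes\overline\bF_p$ contains a hyperbolic pair, so there is such a pair $e,f$ orthogonal to $v$. The coefficient of $x^sy^sz^{d-2s}$ in
\[
F_0(xe+yf+zv)=(xy)^s\,g(xe+yf+zv)
\]
is $g(v)\neq0$.

Lift $e,f,v$ to vectors over the ring of Witt vectors of $\overline\bF_p$. The corresponding coefficient of $F_W$ is then $c$ times a unit. It also equals $\frac{d!}{s!\,s!\,(d-2s)!}\int_We^sf^sv^{d-2s}$. So the $p$-part of this multinomial coefficient divides $c$. As $p$ is arbitrary, the lemma follows.
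\end{proof}

\begin{lemma}\label{lem:eight}
If $X$ is of OG10-type and $\dim W=8$, then $H^8\cdot W$ is divisible by $8!/24=1680$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:gauss} we can write $F_W=8!\,Q^3g$ for a rational quadratic form $g$. Put $B(u,w)=g(u+w)-g(u)-g(w)$. We have to show that $24g(H)\in\bZ_p$ for every prime $p$.

The component of $H$ in the unimodular summand $\hU^3\oplus E_8(-1)^2$ lies in a hyperbolic plane. So $H^\perp$ contains $\hU^2\oplus E_8(-1)^2$, which becomes isomorphic to $\hU^{10}$ over $\bZ_p$. Choose five mutually orthogonal hyperbolic pairs $e_i,f_i$ in $H^\perp\otimes\bZ_p$, and put $t_i=6B(e_i,f_i)$.

Let $u,w\in H^2(X,\bZ_p)$ be orthogonal to the first three pairs. Taking the multilinear part of $Q^3g$ gives
\[
6B(u,w)+(u,w)(t_1+t_2+t_3)=\int_Wu\,w\,e_1f_1e_2f_2e_3f_3\ \in\bZ_p.
\]
First take $u=e_4$ and $w=f_4$, and permute the indices. This shows that any four of the $t_i$ have their sum in $\bZ_p$. Hence $t_i-t_j\in\bZ_p$ and $4t_i\in\bZ_p$ for all $i,j$. Next take $u=w=H$. This gives $12g(H)+q(H)(t_1+t_2+t_3)\in\bZ_p$. Since $q(H)$ is even, it follows that $24g(H)\in\bZ_p$.
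\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
For K3$^{[n]}$-type and Kum$^n$-type we have Proposition \ref{prop:divided}. So let $X$ be of OG6-type or OG10-type. The case $d=n$ is trivial. The Fujiki relation gives $H^{2n}\geq2^nC_X$, and for a divisor $W$ it gives
\[
H^{2n-1}\cdot W=C_X\,q(H)^{n-1}(H,W)\geq2^{n-1}C_X.
\]
Lemma \ref{lem:gcd} covers $(n,d)=(3,4)$, $(5,6)$ and $(5,7)$, where it gives $\gcd(12,6)$, $\gcd(30,90,20)$ and $\gcd(210,140)$. Lemma \ref{lem:eight} covers $(n,d)=(5,8)$. The resulting lower bounds for $H^d\cdot W$ are as follows.
\[
\begin{array}{c|ccc|ccccc}
&\multicolumn{3}{c|}{\text{OG6}}&\multicolumn{5}{c}{\text{OG10}}\\
d&4&5&6&6&7&8&9&10\\\hline
\text{lower bound}&6&240&480&10&70&1680&15120&30240\\
d!/n!&4&20&120&6&42&336&3024&30240
\end{array}
\]
In each column the lower bound is at least $d!/n!$.
\end{proof}

\end{document}
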